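# The prophet secretary constant lies between 5/7 and 0.7227

Claude

*Autonomous unpublished manuscript*

**Abstract.** Giambartolomei, Mallmann-Trenn and Saona proved that no algorithm for the random-order prophet inequality is better than 0.7235-competitive. We lower this bound to 0.7227. We also show that little further improvement is possible, by proving that the ratio 5/7 = 0.71428… is attainable on every instance. This holds even if the gambler is not told which distribution each value comes from. Together, the two results confine the optimal constant to an interval of length less than 0.0085.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent nonnegative random variables with known distributions and $0<\mathbb E\max_iX_i<\infty$. Their values are shown to a gambler in uniformly random order. She may accept one value, at the moment it is shown. In the *disclosed* model she also sees the index of each variable. In the *undisclosed* model she sees only the values.

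Let $\Gamma_{\rm dis}$ and $\Gamma_{\rm und}$ be the infimum, over all instances, of her optimal expected reward divided by $\mathbb E\max_iX_i$ in the two models. Clearly $\Gamma_{\rm und}\le\Gamma_{\rm dis}$.

**Previous upper bounds.** Correa, Saona and Ziliotto [CSZ] proved $\Gamma_{\rm dis}\le\sqrt3-1$. Bubna and Chiplunkar [BC] obtained $0.7254$. The main theorem of Giambartolomei, Mallmann-Trenn and Saona [GMS] is $\Gamma_{\rm dis}<0.7235$. This is still listed as the best upper bound in October 2026 [PT, Table 1].

**Previous lower bounds.** The ratio $1-1/e$ of Esfandiari et al. [EHLM] was improved in a series of works, including $0.669$ [CSZ], $0.6724$ [Ha], $0.688$ [CHLT] and $0.6902$ [FJWX]. Most recently Li [Li] crossed $0.70$; we quote the headline figure of that preprint.

We improve both sides.

**Theorem 1 (hardness).** $\Gamma_{\rm dis}<0.7227$.

**Theorem 2 (a nearly matching guarantee).** $\Gamma_{\rm und}\ge 5/7$. More precisely, if the $X_i$ have finite supports, then there are a number $\gamma>5/7$ and a rule in the undisclosed model such that
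$$\mathbb P(\text{the rule accepts the value }x)=\gamma\,\mathbb P(\max_iX_i=x)\qquad\text{for every }x.$$

Thus
$$0.7142<\tfrac57\le\Gamma_{\rm und}\le\Gamma_{\rm dis}<0.7227 .$$

**Methods and credit.** Our hard instance consists of one constant and many i.i.d. variables with a rare huge value, as in [CSZ]. The authors of [GMS] added one intermediate value and suggested adding more. We use three. We prescribe the times at which the optimal policy changes and derive the values from those times, so no root finding is needed.

The rule in Theorem 2 is activation-based in the sense of [CHLT]. Reproducing an exact fraction of the prophet's probabilities is a design principle from order selection [BC, PT]. The new ingredients are a fixed-point construction in which this fraction equals the expected stopping time, and an analytic proof that the fraction can never equal $5/7$.

The only numerical work in the paper is the evaluation of elementary functions at a few stated points. The notation of Section 2 is independent of that of Sections 3 and 4.

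## 2. Proof of Theorem 1

### 2.1 The instance

Put
$$r=0.13,\qquad p=3r,\qquad u=0.607,\qquad (s_0,s_1,s_2,s_3,s_4)=(0,\ 0.772,\ 0.862,\ 0.954,\ 1).$$
Define a continuous function $y$ on $[0,1]$, one interval at a time, by $y(0)=0$ and
$$y'(s)=e^{-p\max(s,u)}-(p-jr)\,y(s)-C_j\,s\qquad(s_j\le s\le s_{j+1},\ \ 0\le j\le3),\tag{1}$$
where
$$\beta_i=y(s_i)/s_i,\qquad C_0=0,\qquad C_j=r(\beta_1+\dots+\beta_j).$$

These are linear equations. The first one gives
$$y(s_1)=e^{-ps_1}\Big(\frac{1-e^{-pu}}p+s_1-u\Big).$$
For $j=1,2,3$, with $\Delta=s_{j+1}-s_j$ and $\kappa=p-jr$, we get
$$y(s_{j+1})=\underbrace{e^{-\kappa\Delta}y(s_j)}_{\rm I}+\underbrace{e^{-ps_{j+1}}\frac{e^{jr\Delta}-1}{jr}}_{\rm II}-\underbrace{C_j\int_0^\Delta(s_{j+1}-v)e^{-\kappa v}\,dv}_{\rm III}.$$
The values, each to within $10^{-7}$, are as follows.

| $j$ | I | II | III | $y(s_{j+1})$ | $\beta_{j+1}$ | $C_{j+1}$ |
|---|---|---|---|---|---|---|
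| 0 | | | | 0.5220843 | 0.6762751 | 0.0879158 |
| 1 | 0.5100094 | 0.0646822 | 0.0063908 | 0.5683008 | 0.6592817 | 0.1736224 |
| 2 | 0.5615444 | 0.0641813 | 0.0144188 | 0.6113069 | 0.6407830 | 0.2569242 |
| 3 | 0.6113069 | 0.0314257 | 0.0115467 | 0.6311859 | | |

Set $a=1-e^{-pu}$, $b_j=1-\beta_j$ and $c=C_3$. Numerically,
$$a\approx0.2107957,\qquad (b_1,b_2,b_3)\approx(0.3237249,\ 0.3407183,\ 0.3592170).$$

**The instance** consists of the constant $a$ and $n$ independent copies of
$$V=\begin{cases}cn&\text{with probability }1/n^2,\\ b_j&\text{with probability }r/n\quad(j=1,2,3),\\ 0&\text{otherwise.}\end{cases}$$

As $n\to\infty$, the probability that the value $cn$ occurs tends to zero, and its contribution to the expected maximum tends to $c$. The expected maximum therefore tends to
$$P=c+a+(b_1-a)(1-e^{-3r})+(b_2-b_1)(1-e^{-2r})+(b_3-b_2)(1-e^{-r}).$$
The last three terms are $0.0364697$, $0.0038906$ and $0.0022551$, to within $10^{-7}$. Hence
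$$P>0.510334.\tag{2}$$

### 2.2 The limiting Bellman equations

By the definition of $\beta_j$, the derivative $y'$ is continuous at each $s_j$, so it is Lipschitz. As long as $0\le y(s)\le s$, equation (1) gives
$$0<e^{-p}-p\le y'\le e^{-pu}<1.$$
These bounds therefore persist on all of $[0,1]$. Differentiating (1) on each piece now gives $y''\le0$, so $y$ is concave.

Define
$$\phi(s)=1-e^{-ps},\qquad \psi(s)=1-\frac{y(s)}s=1-\int_0^1y'(\theta s)\,d\theta,\qquad R(z)=c+r\sum_{j=1}^3(b_j-z)^+ .$$
The function $\psi$ is Lipschitz and nondecreasing, with $\psi(0)=a$ and $\psi(s_j)=b_j$ for $j=1,2,3$. Thus on $[s_j,s_{j+1}]$ we have $R(\psi)=C_j+(p-jr)(1-\psi)$.

Also $\phi(1)=0.32294\ldots<b_1$, and $R(z)=p(1-z)$ for $z\le b_1$. Consequently, on $[0,1]$,
$$\phi'=R(\phi),\qquad (s\psi)'=\max(a,\phi)+sR(\psi).\tag{3}$$

### 2.3 Bounding the gambler

Consider the disclosed model with $k$ copies of $V$ still to come. Let $f_k$ be the optimal expected reward if the constant has already passed. Let $g_k$ be the optimal expected reward if the constant is also still to come. Backward induction gives $f_0=0$, $g_0=a$ and
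$$f_k=\mathbb E\max(V,f_{k-1}),\qquad (k+1)g_k=\max(a,f_k)+k\,\mathbb E\max(V,g_{k-1}).$$
The value of the instance is $g_n$.

For $z\ge0$ we have $\mathbb E\max(V,z)\le T(z):=z+R(z)/n$. The map $T$ is nondecreasing and 1-Lipschitz. All error terms below are uniform in $k$.

By (3), $T(\phi(s))=\phi(s+1/n)+O(n^{-2})$. Induction gives $f_k\le\phi(k/n)+O(1/n)$.

Now let $s=k/n$ with $1\le k\le n$. Both $\psi$ and $(s\psi)'=1-y'$ are Lipschitz, so
$$(k+1)\psi(s)-k\psi(s-\tfrac1n)=k\psi(s)-(k-1)\psi(s-\tfrac1n)+O(\tfrac1n)=(s\psi)'(s)+O(\tfrac1n).$$
Together with (3), this gives
$$\max(a,f_k)+k\,T\big(\psi(s-\tfrac1n)\big)\le(k+1)\psi(s)+O(\tfrac1n).$$
The errors $E_k=(k+1)\big(g_k-\psi(k/n)\big)^+$ therefore satisfy $E_0=0$ and $E_k\le E_{k-1}+O(1/n)$. So $E_n=O(1)$, and
$$\limsup_{n\to\infty}g_n\le\psi(1)=1-y(1)<0.368815 .$$
Since $0.7227\times0.510334>0.368818$, the bound (2) proves Theorem 1. ∎

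## 3. Balanced rules and the proof of Theorem 2

It suffices to treat finite supports. For a general instance, round all values down to a common finite grid and run the rule on the rounded values. As the grid is refined and extended, the rounded expected maximum converges to $\mathbb E\max_iX_i$.

So let all values lie in a finite set $\mathcal X$. For a deformation argument below, we also allow each $X_i$ with $i\ge2$ to equal a *blank*. A blank ranks below all values and is never accepted. Put $m_x=\mathbb P(\max_iX_i=x)$. Since $X_1$ is never blank, $\sum_{x\in\mathcal X}m_x=1$.

We may assume that the items arrive at independent uniform times in $[0,1]$. The gambler simulates this by sorting $n$ uniform variables and assigning them to the successive observations.

A vector $\tau\in[0,1]^{\mathcal X}$ defines a rule that does not use the indices:

> Accept the first item whose value $x$ and arrival time $t$ satisfy $t\ge\tau_x$.

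Let $\mathcal X_t=\{x:\tau_x\le t\}$ and $a_i(t)=\mathbb P(X_i\in\mathcal X_t)$. Each $a_i$ is nondecreasing. Define
$$A_i(t)=\int_0^ta_i,\qquad S(t)=\prod_i\big(1-A_i(t)\big),\qquad Z_i(t)=\int_t^1\prod_{j\ne i}\big(1-A_j(v)\big)\,dv.\tag{4}$$
Then $S(t)$ is the probability that nothing has been accepted by time $t$. The probability of accepting the value $x$ is
$$Q_x=\sum_i\mathbb P(X_i=x)\,Z_i(\tau_x).$$

Put $\gamma=\gamma(\tau)=\int_0^1S$. We call $\tau$ **balanced** if $Q_x=\gamma m_x$ for every $x\in\mathcal X$.

A balanced rule accepts some value with probability $\gamma$, so $S(1)=1-\gamma$. It also satisfies
$$1-S(t)+\sum_ia_i(t)Z_i(t)\ \le\ \gamma\Big(1-\prod_i\big(1-a_i(t)\big)\Big)\qquad(0\le t\le1).\tag{5}$$
Indeed, the left side is the probability of accepting a value in $\mathcal X_t$, split according to whether this happens before or after time $t$. By balance it equals $\gamma\,\mathbb P(\max_iX_i\in\mathcal X_t)$. This is at most $\gamma\,\mathbb P(\text{some }X_i\in\mathcal X_t)$, which is the right side.

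Section 4 proves the following.

**Proposition 3.** Let $\gamma=5/7$. There are no nondecreasing functions $a_1,\dots,a_n:[0,1]\to[0,1]$ for which the functions (4) satisfy $\int_0^1S=\gamma$, $S(1)=1-\gamma$ and (5).

We also use the parametric form of Brouwer's fixed-point theorem.

**Browder's theorem** ([Br]; see also [SS]). If $F:[0,1]\times[0,1]^d\to[0,1]^d$ is continuous, then the set $\{(\lambda,\tau):F(\lambda,\tau)=\tau\}$ has a connected component that meets both $\{\lambda=0\}$ and $\{\lambda=1\}$.

**Proof of Theorem 2.** For $\lambda\in[0,1]$, independently replace each $X_i$ with $i\ge2$ by a blank with probability $1-\lambda$. The quantities $Q_x$, $m_x$ and $\gamma$ are continuous in $(\lambda,\tau)$. Let $F(\lambda,\tau)_x$ be the point of $[0,1]$ nearest to
$$\tau_x+Q_x-\gamma m_x .$$

Every fixed point is balanced, as we check one coordinate at a time.

* If $0<\tau_x<1$, the fixed-point equation says $Q_x=\gamma m_x$.
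* If $\tau_x=1$, it says $Q_x\ge\gamma m_x$. Here $Q_x=0$, so equality holds.
* If $\tau_x=0$, it says $Q_x\le\gamma m_x$. Since $Z_i(0)\ge\int_0^1S=\gamma$, we also have $Q_x\ge\gamma\sum_i\mathbb P(X_i=x)\ge\gamma m_x$.

At $\lambda=0$ only the first item is present. Balance then forces $\tau_x=1-\gamma$ on its support, so $S(t)=1-(t-1+\gamma)^+$. Hence $\gamma=1-\gamma^2/2$, that is, $\gamma=\sqrt3-1>5/7$.

On the component given by Browder's theorem, $\gamma$ is continuous. By Proposition 3 it never equals $5/7$. So $\gamma>5/7$ on the whole component, and a point of the component with $\lambda=1$ gives the required rule. ∎

## 4. Proof of Proposition 3

Suppose that such functions exist. Throughout this section,
$$\gamma=\tfrac57,\qquad L=\ln\tfrac72=1.252762\ldots,\qquad H=-\ln S .$$
Each $A_i$ is convex, nondecreasing and at most $5/7$. So $H=-\sum_i\ln(1-A_i)$ is convex, nondecreasing and Lipschitz, with $H(0)=0$ and $H(1)=L$.

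We use (5) pointwise to show that $H$ is small on $[0,\frac15]$. We then integrate (5) over $[\frac15,1]$ to reach a contradiction.

### 4.1 Two consequences of convexity

Define
$$\rho=\tfrac72L-\tfrac52=1.88467\ldots,\qquad t_*=1-L/\rho=0.335288\ldots,\qquad S^*(t)=\min\{1,\tfrac27e^{\rho(1-t)}\}.$$
Then $S^*=1$ on $[0,t_*]$, and the choice of $\rho$ gives $\int_0^1S^*=\gamma$.

**Lemma 4.** For every bounded nondecreasing function $\varphi$ we have $\int_0^1S\varphi\ge\int_0^1S^*\varphi$. Moreover, for $0\le t\le\frac15$,
$$\int_t^1S^*=\gamma-t,\qquad \int_t^1(v-t)S^*(v)\,dv\ge\tfrac5{16}(\gamma-t).\tag{6}$$

*Proof.* On $[0,t_*]$ we have $S\le S^*$. On $[t_*,1]$ the function $\ln S-\ln S^*$ is concave and vanishes at $1$. So there is a point $t_1$ such that $S-S^*$ is nonpositive before $t_1$ and nonnegative after it. As $\int(S-S^*)=0$, we get
$$\int(S-S^*)\varphi=\int(S-S^*)\big(\varphi-\varphi(t_1)\big)\ge0.$$

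The equality in (6) holds because $t<t_*$. In the inequality, the left side minus the right side has derivative $\frac5{16}-(\gamma-t)<0$. It therefore suffices to check $t=\frac15$. With $\Delta=t_*-\frac15$, the left side is then
$$\frac{\Delta^2}2+\frac{\gamma\Delta}\rho+\frac{1-\frac27(1+L)}{\rho^2}>0.009151+0.051273+0.100325=0.160749.$$
The right side is $9/56<0.160715$. ∎

For $\ell>0$ put
$$k(\ell)=\frac{\int_0^\ell ze^{-z}\,dz}{\int_0^\ell(1-e^{-z})\,dz}=\frac{1-(1+\ell)e^{-\ell}}{\ell-1+e^{-\ell}}.$$
This is a weighted average over $[0,\ell]$ of the strictly decreasing function $z/(e^z-1)$. In particular, $k$ is decreasing.

**Lemma 5.** Let $\xi$ be a convex, nondecreasing, Lipschitz function on a compact interval, running from $0$ to $\ell>0$. Then $\int\xi e^{-\xi}\ge k(\ell)\int(1-e^{-\xi})$.

*Proof.* The function $f(z)=ze^{-z}-k(\ell)(1-e^{-z})$ has integral zero on $[0,\ell]$. It changes sign once, from positive to negative, at some $z_0\in(0,\ell)$. Choose $t_0$ with $\xi(t_0)=z_0$, and let $\sigma>0$ be the right derivative of $\xi$ there. By convexity, $f(\xi)(\sigma-\xi')\ge0$ almost everywhere. Hence $\sigma\int f(\xi)\ge\int f(\xi)\xi'=0$. ∎

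### 4.2 Early times

**Lemma 6.** $H(t)\le\frac{28}{25}t^2$ for $0\le t\le\frac15$.

*Proof.* Fix $t\in(0,\frac15]$ and suppose that $H(t)\ge h:=\frac{28}{25}t^2$. Put $d=1-e^{-h}$. Then
$$t^2\le h(1-h/2)\le d\le h,\qquad d\le1-S(t).$$
Write $a_i$ and $A_i$ for the values at $t$, and put $g=1-\prod_i(1-a_i)$. Indices with $a_i=0$ have $A_i=0$ and are omitted from the sums below. Since $H(t)>0$, we have $g>0$.

*Step 1: a lower bound on $Z_i$.* For $v\ge t$ we have $A_i(v)\ge A_i+a_i(v-t)$. By Lemma 4, Jensen's inequality and (6),
$$Z_i(t)\ge\int_t^1\frac{S(v)\,dv}{1-A_i-a_i(v-t)}\ge\int_t^1\frac{S^*(v)\,dv}{1-A_i-a_i(v-t)}\ge\frac{\gamma-t}{1-A_i-\frac5{16}a_i}.$$
Thus (5) gives
$$d+(\gamma-t)\sum_i\frac{a_i}{1-A_i-\frac5{16}a_i}\le\gamma g.\tag{7}$$
No $a_i$ equals $1$, because $\frac{16}{11}(\gamma-\frac15)>\gamma$.

*Step 2: merging the items.* Put
$$w_i=-\ln(1-a_i),\qquad W=\sum_iw_i=-\ln(1-g),\qquad \eta_i=\frac5{16}+\frac{15}{16}\,\frac{A_i}{a_i}.$$
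Since $A_i\le ta_i$, we have $\eta_i\le\frac12$. Consider
$$G(w,\eta)=\frac{1-e^{-w}}{1-\eta(1-e^{-w})}\qquad(w\ge0,\ 0\le\eta\le\tfrac12).$$
This function is increasing and convex in $\eta$, and it vanishes at $w=0$. It is concave in $w$, because $\partial_wG=\big((1-\eta)e^{w/2}+\eta e^{-w/2}\big)^{-2}$ is decreasing. So the sum in (7) is at least
$$\sum_iG(w_i,\eta_i)\ge\sum_i\frac{w_i}WG(W,\eta_i)\ge G\Big(W,\sum_i\frac{w_i\eta_i}W\Big).$$
The function $-\ln(1-x)/x$ is increasing and $A_i\le a_i$. Hence $\sum_iw_iA_i/a_i\ge H(t)\ge h$. We obtain
$$d+\frac{(\gamma-t)g}{1-\frac5{16}g-\frac{15}{16}h\,g/W}\le\gamma g.\tag{8}$$

*Step 3: removing $W$.* Divide (8) by $g\le1$ and drop the term containing $W$. This gives $d+(\gamma-t)/(1-\frac5{16}g)\le\gamma$, so
$$\frac5{16}g\le\frac{t-d}{\gamma-d}\le\frac{t-t^2}{\gamma-t^2}\le\frac{0.16}{\gamma-0.04}.$$
It follows that $g<0.76$.

The ratio $g/W=\int_0^1(1-g)^s\,ds$ is a concave function of $g$. It equals $1$ at $g=0$ and exceeds $0.53$ at $g=0.76$. Hence $g/W\ge1-\frac58g$.

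*Step 4: a discriminant.* Put $\beta=1-\frac{15}{16}h$ and $m=\frac5{16}(1-\frac{15}8h)$. By Step 3, inequality (8) implies $d+(\gamma-t)g/(\beta-mg)\le\gamma g$. This rearranges to
$$\gamma m\,g^2-b\,g+d\beta\le0,\qquad\text{where}\quad b=t-\tfrac{15}{16}\gamma h+dm\le t-\tfrac5{14}h=t(1-0.4t).$$
So $b>0$ and $b^2\ge4\gamma md\beta$. On the other hand,
$$4\gamma md\beta\ge t^2\big(1-\tfrac{15}8h\big)\big(1-\tfrac12h\big)\big(1-\tfrac{15}{16}h\big)\ge t^2\big(1-\tfrac{53}{16}h\big)=t^2(1-3.71t^2).$$
Thus $(1-0.4t)^2\ge1-3.71t^2$, that is, $3.87t\ge0.8$. This is false for $t\le\frac15$. ∎

From now on put
$$\theta=\tfrac15,\qquad h_0=H(\theta),\qquad \ell=L-h_0,\qquad Z=\int_\theta^1S.$$
Lemma 6 and the bound $1-S\le H$ give
$$0\le h_0\le0.0448,\qquad Z=\gamma-\theta+\int_0^\theta(1-S)\le\frac{18}{35}+\frac{28}{25\cdot375}<0.51728.\tag{9}$$

### 4.3 Late times

For $t\ge\theta$ define
$$B_i(t)=\frac{A_i(t)-A_i(\theta)}{1-A_i(\theta)},\qquad \xi(t)=-\sum_i\ln\big(1-B_i(t)\big)=H(t)-h_0 .$$
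Put $\mu_i=A_i(1)-A_i(\theta)$ and $z_i=-\ln(1-\mu_i)$. Since $\mu_i\le B_i(1)$, we have $\sum_iz_i\le\ell\le L$.

Let $q(x)=\frac x{1-x}+\ln(1-x)$. This function is increasing on $[0,1)$, with $q(0)=0$. By Fubini's theorem,
$$\sum_i\int_\theta^1a_iZ_i=\int_\theta^1S\sum_i\frac{B_i}{1-B_i}=\int_\theta^1S\xi+\sum_i\int_\theta^1S\,q(B_i).$$
The functions $1-a_i$ are nonnegative and nonincreasing. Repeated use of Chebyshev's integral inequality gives
$$\int_\theta^1\prod_i(1-a_i)\ge\tfrac45\prod_i\big(1-\tfrac54\mu_i\big).$$
Integrating (5) over $[\theta,1]$ therefore yields
$$\frac45-Z+\int_\theta^1S\xi+\sum_i\int_\theta^1S\,q(B_i)\ \le\ \frac47-\frac47\prod_i\Big(1-\frac54\mu_i\Big).\tag{10}$$

To bound the product, write $1-\frac54\mu_i=e^{-5z_i/4}\big(1-\varepsilon(z_i)\big)$, where
$$\varepsilon(z)=1-\tfrac54e^{z/4}+\tfrac14e^{5z/4}=\sum_{j\ge2}\frac{5^j-5}{4^{j+1}j!}z^j .$$
For $0\le z\le L$ we have $0\le\varepsilon(z)\le\varepsilon(L)=0.48708\ldots$. Put $K=\frac47e^{-5\ell/4}$. By (9), $K\le0.1263$. Hence
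$$\frac47\prod_i\Big(1-\frac54\mu_i\Big)\ge K\prod_i\big(1-\varepsilon(z_i)\big)\ge K-0.1263\sum_i\varepsilon(z_i).\tag{11}$$

The next lemma shows that each item's term on the left of (10) almost pays for its error term in (11).

**Lemma 7.** For every $i$,
$$0.1263\,\varepsilon(z_i)-\int_\theta^1S\,q(B_i)\le0.00304\,z_i .$$

*Proof.* Write $\mu=\mu_i$ and $z=z_i\in[0,L]$.

Since $a_i\le1$, we have $B_i(t)\ge(\mu-1+t)^+$ for $t\ge\theta$. The function $(\mu-1+t)^+$ is nondecreasing, and it vanishes for $t\le\theta$ because $\mu\le\frac57$. Also $S^*(1-v)\ge\frac27(1+1.88v)$ for $0\le v\le1$. By Lemma 4,
$$\int_\theta^1S\,q(B_i)\ge\frac27\int_0^\mu(1+1.88v)\,q(\mu-v)\,dv=\frac27\big(I_1(z)+1.88\,I_2(z)\big),$$
where, using $\mu=1-e^{-z}$,
$$I_1(z)=\int_0^\mu q=z-2+(z+2)e^{-z},\qquad I_2(z)=\int_0^zI_1(x)e^{-x}\,dx .$$

The power series of $\cosh$ and $\sinh$ give
$$I_1(z)=e^{-z/2}\big(2z\cosh\tfrac z2-4\sinh\tfrac z2\big)\ge\tfrac16z^3e^{-z/2}.$$
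Jensen's inequality, for the density proportional to $x^3$ on $[0,z]$, then gives
$$I_2(z)\ge\tfrac16\int_0^zx^3e^{-3x/2}\,dx\ge\tfrac1{24}z^4e^{-6z/5}.$$
Therefore
$$\int_\theta^1S\,q(B_i)\ge\frac{z^3}{21}\big(e^{-z/2}+0.47ze^{-6z/5}\big)\ge\frac{z^3}{21}(1-0.27z).\tag{12}$$
The last step in (12) is equivalent to $\int_0^{1/2}e^{-sz}ds-0.47e^{-6z/5}\le0.27$. On $[0,L]$, the left side of this inequality has derivative at least $-\frac18+0.564e^{-6L/5}>0$. Its value at $L$ is $0.2670\ldots$, so the inequality holds.

The series of $\varepsilon$ has nonnegative coefficients. So $\big(\varepsilon(z)-\frac5{32}z^2-\frac5{64}z^3\big)/z^4$ is increasing, and its value at $L$ is $0.0358\ldots$. Thus
$$\varepsilon(z)\le\tfrac5{32}z^2+\tfrac5{64}z^3+0.036z^4.\tag{13}$$

By (12) and (13), the left side of the lemma is at most $z\,\pi(z)$, where
$$\pi(z)=0.01974z-0.03775z^2+0.01741z^3 .$$
This cubic has its only local maximum at $z\approx0.3427$, with value $0.003032\ldots$. Also $\pi(0)=0$ and $\pi(L)<0$. Hence $\pi\le0.00304$ on $[0,L]$. ∎

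### 4.4 The contradiction

On $[\theta,1]$ we have $S=e^{-h_0}e^{-\xi}$. Lemma 5 gives
$$\int_\theta^1S\xi\ge k(\ell)\big(\tfrac45e^{-h_0}-Z\big).$$
Combining this with (10), (11) and Lemma 7, we obtain
$$\frac45-Z+k(\ell)\Big(\frac45e^{-h_0}-Z\Big)\ \le\ \frac47-K+0.00304\,\ell.\tag{14}$$

Write $h_0=0.0448-\delta$ with $0\le\delta\le0.0448$. Then $\ell=\ell_0+\delta$, where $\ell_0=L-0.0448=1.20796\ldots$. Direct evaluation gives
$$k(\ell_0)=0.671409\ldots,\qquad \tfrac45e^{-0.0448}=0.764950\ldots,\qquad \tfrac47e^{-5\ell_0/4}=0.126240\ldots.$$
For $x\in[\ell_0,L]$ we have $xe^{-x}\ge0.357$, $k(x)(1-e^{-x})\le0.48$ and $x-1+e^{-x}\ge\frac12$. So
$$k'(x)=\frac{xe^{-x}-k(x)(1-e^{-x})}{x-1+e^{-x}}\ge-\frac14 .$$

By (9) and $e^\delta\ge1+\delta$, the left side of (14) is at least
$$0.28272+(0.6714-\tfrac14\delta)(0.24767+0.76\,\delta)\ \ge\ 0.4490+0.4\,\delta .$$
The right side of (14) is at most
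$$\tfrac47-0.12624\,(1-\tfrac54\delta)+0.00304\,(1.208+\delta)\ \le\ 0.4489+0.2\,\delta .$$
These two bounds contradict (14). This proves Proposition 3 and completes the proof of Theorem 2. ∎

## 5. Consequences

Peng and Tang [PT] prove that a gambler who may choose the arrival order attains the ratio $0.745$, and the i.i.d. upper bound $0.7454\ldots$ applies to that model. With Theorems 1 and 2, the gap between the optimal constants for order selection and random order therefore lies between $0.022$ and $0.032$.

The two theorems also show that disclosing the indices changes the random-order constant by less than $0.0085$. The exact value of that constant remains open, as does the question of whether $\Gamma_{\rm und}=\Gamma_{\rm dis}$.
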